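\documentclass[10pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage[unicode]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Sent}{\mathrm{Sent}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\trdeg}{\mathrm{trdeg}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\Lring}{\mathfrak{L}_{\rm ring}}
\newcommand{\Lval}{\mathfrak{L}_{\rm val}}
\newcommand{\ls}[1]{#1(\!(t)\!)}
\newcommand{\FF}{\mathbb{F}}
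\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\Ext}{\mathrm{E}}

\title{Universal-existential theories of local fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq2$ and let $q$ be a power of a prime $p>n!$.
We show that in $\ls{\FF_q}$ every universal formula with $n$ quantifiers is effectively equivalent to an existential formula.
Consequently, sentences with any number of universal quantifiers followed by $n$ existential quantifiers are no harder to decide than universal sentences, and they are decidable under a weak form of resolution of singularities.
The parameter $t$ is allowed and the degrees of the polynomials are unrestricted.
The main step is an Ax--Kochen/Ershov principle for extensions of small transcendence degree of extremal valued fields, which we prove by means of Chow forms.
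\end{abstract}

\maketitle

\section{Introduction}

\noindent
Much of what is known about the first-order theory of $\ls{\FF_p}$ goes back to the transfer principle of \cite{AxK65}.

\begin{theorem}[Ax--Kochen 1965]\label{thm:AK}
For each sentence $\varphi$ in the language of valued fields there is a number $p_0$ such that, for all primes $p>p_0$, $\varphi$ holds in $\ls{\FF_p}$ if and only if it holds in $\mathbb{Q}_p$.
\end{theorem}

The number $p_0$ depends on the degrees of the polynomials in $\varphi$. For a fixed $p$ the theorem therefore says nothing about equations like $y^p-y+tz^p=x$, and whether $\Th(\ls{\FF_q})$ is decidable is a well-known open problem.
Kuhlmann \cite{Kuh01} used equations of this kind to show that the obvious analogue of the axioms of $\mathbb{Q}_p$ is incomplete.
Anscombe and Kuhlmann \cite{AK16} then asked whether one obtains a complete system by requiring the field to be {\em extremal}, which means that for every polynomial $f$ in several variables, $v(f(\underline{x}))$ attains a maximum as $\underline{x}$ ranges over tuples from the valuation ring.

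Progress has been made on fragments of the theory, mostly under the following hypothesis from \cite{ADF23}, which follows from local uniformization.
\begin{itemize}
\item[(R4)] A large field $k$ is existentially closed in each extension that has a $k$-rational place.
\end{itemize}

\begin{theorem}[\cite{ADF23,AF25}]\label{thm:known}
Let $k$ and $l$ be fields.
\begin{enumerate}[$(a)$]
\item Assume {\rm(R4)}. Then decidability of $\Th_\exists(k)$ implies decidability of $\Th_\exists(\ls{k},v_t,t)$.
\item Assume {\rm(R4)} or ${\rm char}(k)=0$. Then $\Th_{\forall\exists}(k)\subseteq\Th_{\forall\exists}(l)$ implies $\Th_{\forall\exists}(\ls{k},v_t,t)\subseteq\Th_{\forall\exists}(\ls{l},v_t,t)$.
\item Assume ${\rm char}(k)=0$. Then decidability of $\Th_{\forall\exists}(k)$ implies decidability of $\Th_{\forall\exists}(\ls{k},v_t,t)$.
\end{enumerate}
\end{theorem}

Part $(a)$ refines a theorem of Denef and Schoutens \cite{DS03}. Further results on existential theories and on (R4) are in \cite{AF16,AF26,Dit26,KK26}.
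Anscombe and Fehm point out that their proof of $(b)$ yields no algorithm in positive characteristic \cite[Remark 6.13]{AF25}, so $(c)$ has no counterpart there even under (R4).
Assuming (R4), they do decide sentences whose universal quantifiers range over the residue field, and sentences without $t$ that have a single universal quantifier.
Over $\FF_q$, such universal quantifiers can be replaced by finitely many test values.

In this paper we allow arbitrarily many universal quantifiers over the field, and we bound instead the number of existential quantifiers.
We write $\Th_{\forall\exists_n}$ for the part of a theory generated by the sentences
$$
 \forall x_1,\dots,x_m\,\exists y_1,\dots,y_n\;\psi(\underline{x},\underline{y}),
$$
with $m$ arbitrary and $\psi$ quantifier-free.
Our results hold in characteristic $p>n!$. Unlike the bound in Theorem \ref{thm:AK}, this depends neither on $m$ nor on $\psi$. For local fields we obtain:

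\begin{theorem}\label{thm:intro_local}
Let $n\geq2$, let $q$ be a power of a prime $p>n!$, and let $K=\ls{\FF_q}$.
\begin{enumerate}[$(a)$]
\item From a universal formula with at most $n$ quantifiers one can compute an existential formula that is equivalent to it in $(K,v_t,t)$.
\item If $f\colon X\rightarrow\mathbb{A}^m$ is a morphism of $K$-schemes of finite type whose fibres have dimension less than $n$, then the complement of $f(X(K))$ in $K^m$ is diophantine.
\item $\Th_{\forall\exists_n}(K,v_t,t)$ is many-one equivalent to $\Th_\forall(K,v_t,t)$.
\item If {\rm(R4)} holds, then $\Th_{\forall\exists_n}(K,v_t,t)$ is decidable, and it is shared by all extremal fields of characteristic $p$ with a distinguished uniformizer and residue field $\FF_q$.
\end{enumerate}
\end{theorem}

Parts $(a)$--$(c)$ are unconditional. By $(c)$, the hypothesis (R4) enters the decision procedure only through the existential theory.
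For general residue fields and the fragment $\forall\exists_n$, we remove (R4) from Theorem \ref{thm:known}$(b)$ and supply the missing counterpart of Theorem \ref{thm:known}$(c)$:

\begin{theorem}\label{thm:intro_Laurent}
Let $n\geq2$ and let $k$ and $l$ be fields of characteristic $p>n!$.
\begin{enumerate}[$(a)$]
\item If $\Th_{\forall\exists}(k)\subseteq\Th_{\forall\exists}(l)$, then $\Th_{\forall\exists_n}(\ls{k},v_t,t)\subseteq\Th_{\forall\exists_n}(\ls{l},v_t,t)$.
\item $\Th_{\forall\exists_n}(k(t)^h,v_t,t)=\Th_{\forall\exists_n}(\ls{k},v_t,t)$.
\item If {\rm(R4)} holds, then $\Th_{\forall\exists_n}(\ls{k},v_t,t)$ is many-one reducible to $\Th_{\forall\exists}(k)$.
\end{enumerate}
\end{theorem}

Both theorems come from the following unconditional Ax--Kochen/Ershov principle.

\begin{theorem}\label{thm:intro_AKE}
Let $n\geq2$ and let $(K,v)$ be an extremal field of characteristic $p>n!$ with uniformizer $t$.
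Let $(L,w)$ be an extension of $(K,v)$ in which $t$ is a uniformizer and $Kv\preccurlyeq_\exists Lw$.
If $\trdeg(L/K)<n$, or if $L$ is generated over $K$ by $n$ elements, then $(K,v)\preccurlyeq_\exists(L,w)$.
\end{theorem}

We have not been able to remove the bound on $p$. The decidability of $\Th_{\forall\exists}(\ls{\FF_q},v_t,t)$ and of the full theory remains open, even under (R4); see Question \ref{q:all}.

For tame fields, principles of this kind are proved one transcendental element at a time \cite{Kuh16}. That method is not available here, because an intermediate field of $L/K$ need not have an extremal relative algebraic closure.
We instead choose a whole transcendence basis at once. After passing to a coarsening of the valuation, we find one over which $L$ has local degree at most $(d+1)!$, where $d=\trdeg(L/K)$. This degree is less than $p$, so it involves no defect.
The number $(d+1)!$ is Mumford's bound for the multiplicities of asymptotically Chow semistable varieties \cite[\S3]{Mum77}.
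The idea of finding a good model without extending the base field, by optimizing a valuation over all lattices, is taken from Koll\'ar \cite{Kol97}; see also \cite{AFK22}.
We show that every function field has a linear system that is close enough to semistable for these two ideas to apply, and that extremality is enough to carry out the optimization over a non-noetherian valuation ring.

Section \ref{sec:extremal} contains the optimization, and Section \ref{sec:Chow} applies it to Chow forms.
In Section \ref{sec:rational} we show how a local degree prime to $p$ allows one to lower the transcendence degree.
Theorem \ref{thm:intro_AKE} is proved in Section \ref{sec:ec}, and the other two theorems in Section \ref{sec:Laurent}.

\section{Extremal fields}\label{sec:extremal}

\noindent
For a valued field $(K,v)$ we write $\OO_v$, $\mathfrak{m}_v$, $vK$, $Kv$ and $K^h$ for the valuation ring, its maximal ideal, the value group, the residue field and the henselization. Our reference for valuations is \cite{EP05}.
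A {\em uniformizer} is an element $t$ of least positive value. Given one, we identify $\ZZ v(t)$ with $\ZZ$.
We use the one-sorted language $\Lval=\Lring\cup\{\OO\}$ and its expansion $\Lval(\varpi)$ by a constant for a uniformizer.
Fragments are denoted as in \cite[\S2]{AF25}. In particular, the {\em $\forall\exists_n$-formulas} are those built by $\wedge$, $\vee$ and $\forall$ from prenex existential formulas with at most $n$ quantifiers.

\begin{definition}
A valued field $(K,v)$ is {\em extremal} if for all $m$ and all $f\in K[X_1,\dots,X_m]$ the subset $\{v(f(\underline{x})):\underline{x}\in\OO_v^m\}$ of $vK\cup\{\infty\}$ has a maximum.
We let $\Ext_p$ be the $\Lval(\varpi)$-theory of extremal fields of characteristic $p$ with a distinguished uniformizer.
\end{definition}

The theory $\Ext_p$ is computably axiomatized, with one extremality axiom for each number of variables and each degree.

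\begin{fact}[{\cite{AKP12}, \cite[Theorem 1.1]{AK16}}]\label{fact:extremal}
If $(K,v,t)\models\Ext_p$, then $(K,v)$ is henselian, $vK$ is a $\ZZ$-group, and $[K':K]=(vK':vK)[K'v:Kv]$ for every finite extension $K'/K$.
Conversely, a field with value group $\ZZ$ whose finite extensions satisfy this equality is extremal.
In particular, $(\ls{k},v_t,t)$ and $(k(t)^h,v_t,t)$ are models of $\Ext_p$ for every field $k$ of characteristic $p$.
\end{fact}

For the rest of this section let $(K,v,t)\models\Ext_p$ and $\OO=\OO_v$.

\begin{lemma}\label{lem:max}
Let $P_1,\dots,P_r\in K[\underline{X}]$ and $h\in\OO[\underline{X}]$, let $0\neq s\in\OO$, and let $a\geq1$ and $b\geq0$ be integers.
If $S=\{\underline{x}\in\OO^m:v(h(\underline{x}))\leq v(s)\}$ is not empty, then
$$
 \phi(\underline{x})\;=\;a\min_i v(P_i(\underline{x}))-b\,v(h(\underline{x}))
$$
attains a maximum in $vK\cup\{\infty\}$ on $S$.
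\end{lemma}

\begin{proof}
For polynomials $Q_1,\dots,Q_j$, the nonzero summands of $Q=\sum_{i=1}^jt^{i-1}Q_i^j$ have distinct values at every point. Hence $v(Q)$ exceeds $j\min_iv(Q_i)$ by one of $0,\dots,j-1$.
A point that maximizes $v(Q)$ therefore maximizes $\min_iv(Q_i)$.

Fix $\underline{x}_0\in S$. We may assume that $\phi(\underline{x}_0)<\infty$. Choose $c\in K$ with $v(c)=\phi(\underline{x}_0)+bv(s)-1$.
By the first paragraph, the function
$$
 \chi(\underline{x},y)\;=\;\min\Big\{v\big(y^bP_1(\underline{x})^a\big),\dots,v\big(y^bP_r(\underline{x})^a\big),\;v\big(c\,(1-s^{-1}y\,h(\underline{x}))\big)\Big\}
$$
attains a maximum on $\OO^{m+1}$, say at $(\underline{x}_1,y_1)$.
For $\underline{x}\in S$ we have $\chi(\underline{x},s/h(\underline{x}))=\phi(\underline{x})+bv(s)$.
Taking $\underline{x}=\underline{x}_0$ gives $\chi(\underline{x}_1,y_1)>v(c)$, so $v(y_1h(\underline{x}_1))=v(s)$.
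Thus $\underline{x}_1\in S$, and
$\phi(\underline{x}_1)+bv(s)\geq\chi(\underline{x}_1,y_1)\geq\phi(\underline{x})+bv(s)$ for all $\underline{x}\in S$.
\end{proof}

Let $V$ be a $K$-vector space of dimension $N$ and let $R\neq0$ be a polynomial function on $V^{\oplus(d+1)}$.
A basis $e_1,\dots,e_N$ of $V$ turns $R$ into a polynomial in variables $X_{ij}$, where $X_{ij}$ is the coefficient of $e_j$ in the $i$-th argument $(0\leq i\leq d)$.
The {\em multidegree} of a monomial is $(m_1,\dots,m_N)$, where $m_j$ is its total degree in $X_{0j},\dots,X_{dj}$. We call $m_j$ its {\em $e_j$-degree}.

\begin{definition}
Let $E>0$ be rational. A monomial is {\em $E$-admissible} if
$$
 m_{j+1}+\dots+m_N\;\leq\;E\,(N-j)\qquad\text{for all }0\leq j<N.
$$
We say that $R$ has {\em slope at most $E$} if, for every basis of $V$, some $E$-admissible monomial occurs in $R$ with nonzero coefficient.
\end{definition}

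A {\em lattice} in $V$ is the $\OO$-span $\Lambda$ of a basis. We let $v_\Lambda(R)$ be the least value of a coefficient of $R$ with respect to this basis.
This depends only on $\Lambda$, and $v_\Lambda(RR')=v_\Lambda(R)+v_\Lambda(R')$ by Gauss's lemma.

\begin{proposition}\label{prop:lattice}
If $R$ has slope at most $E$, then there is a lattice $\Lambda$ such that for every basis $e_1,\dots,e_N$ of $\Lambda$, the lattice $\Lambda'$ spanned by $e_1,\dots,e_{N-1},te_N$ satisfies
$v_{\Lambda'}(R)-v_\Lambda(R)\leq\lfloor E\rfloor$.
\end{proposition}

\begin{proof}
Identify $V$ with $K^N$ and scale $R$ so that $v_{\OO^N}(R)=0$.
For $g\in{\rm GL}_N(K)$ put $\nu(g)=v_{g\OO^N}(R)$. This is the least value of a coefficient of $R\circ g$, and these coefficients are polynomials in the entries of $g$.

Apply Lemma \ref{lem:max} to the coefficients of the $E$-admissible monomials, with $h=\det$, $s=a=1$ and $b=0$.
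These coefficients have no common zero in ${\rm GL}_N(\OO)$, so the maximum is some $\beta\in vK$ with $\beta\geq0$.
Thus for each $g\in{\rm GL}_N(\OO)$, some $E$-admissible monomial of $R\circ g$ has a coefficient of value at most $\beta$.

Now let $g$ be any matrix over $\OO$ with $\det g\neq0$. As $\OO$ is a valuation ring, we can write $g=g_1\,{\rm diag}(c_1,\dots,c_N)\,g_2$ with $g_1,g_2\in{\rm GL}_N(\OO)$, where the values $\gamma_j=v(c_j)$ satisfy $0=:\gamma_0\leq\gamma_1\leq\dots\leq\gamma_N$.
Let $(m_1,\dots,m_N)$ be the multidegree of a monomial chosen as above for $g_1$. Summation by parts gives
\begin{equation}\label{eq:bound}
 \nu(g)\;\leq\;\beta+\sum_{j=1}^Nm_j\gamma_j\;=\;\beta+\sum_{j=0}^{N-1}(\gamma_{j+1}-\gamma_j)(m_{j+1}+\dots+m_N)\;\leq\;\beta+E\,v(\det g).
\end{equation}

Choose a rational number $E'$ with $E<E'<\lfloor E\rfloor+1$, and $s\in\OO\setminus\{0\}$ with $(E'-E)(v(s)-1)\geq\beta$.
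By Lemma \ref{lem:max}, the function $\nu(g)-E'v(\det g)$ attains a maximum on the set $S$ of matrices over $\OO$ with $v(\det g)\leq v(s)$. Let $g$ attain it, and put $\Lambda=g\OO^N$.
Comparing with the identity matrix shows that the maximum is at least $0$. So \eqref{eq:bound} yields $(E'-E)v(\det g)\leq\beta$, and hence $v(\det g)+1\leq v(s)$.
Every $\Lambda'$ as in the statement is therefore of the form $g'\OO^N$ with $g'\in S$ and $v(\det g')=v(\det g)+1$.
By maximality $\nu(g')-\nu(g)\leq E'$. Since $1$ is the least positive element of $vK$, this difference is at most $\lfloor E\rfloor$.
\end{proof}

\section{Chow forms}\label{sec:Chow}

\noindent
In this section $K$ is an infinite field and $L/K$ is a finitely generated regular extension of transcendence degree $d\geq1$.
For a finite-dimensional $K$-subspace $V\subseteq L$ let $L_V$ be the extension of $K$ generated by the quotients of nonzero elements of $V$, and let $V^j$ be the span of all products of $j$ elements of $V$.
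We call $V$ {\em big} if $[L:L_V]$ is finite.
In that case $X_V={\rm Proj}\bigoplus_jV^j$ is a geometrically integral projective variety of dimension $d$ with function field $L_V$, and $V$ is its space of linear forms.

Let $C_V$ be the Chow form of $X_V$. This is a polynomial function on $V^{\oplus(d+1)}$, defined over $K$ and unique up to a scalar. We use the following classical properties, which hold in every characteristic \cite[Ch.~I, \S9]{Sam55}. Here $\Omega$ is any algebraically closed extension of $K$.
\begin{enumerate}[(C1)]
\item $C_V$ is irreducible and homogeneous of degree $\deg X_V$ in each argument. It does not change when a multiple of one argument is added to another.
\item For $f_0,\dots,f_d\in V\otimes\Omega$ we have $C_V(f_0,\dots,f_d)=0$ if and only if the $f_i$ have a common zero in $X_V(\Omega)$.
\item If the coordinates of $f_1,\dots,f_d\in V\otimes\Omega$ are algebraically independent over $K$, then $f_1=\dots=f_d=0$ cuts out $\deg X_V$ reduced points $P$ of $X_V$, each generic over $K$, and $C_V(f_0,f_1,\dots,f_d)=c\prod_Pf_0(P)$ as polynomials in $f_0$, with $c\in\Omega^\times$.
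\end{enumerate}
For big $V$ we put
$$
 R_V=C_V^{\,[L:L_V]}\qquad\text{and}\qquad D(V)=[L:L_V]\cdot\deg X_V,
$$
and otherwise $R_V=1$ and $D(V)=0$. So $R_V$ is homogeneous of total degree $(d+1)D(V)$.

The first lemma is a case of the principle that initial terms of Chow forms are Chow forms of limit cycles, cf.~\cite{KSZ92}. We give a proof because we need it in positive characteristic.

\begin{lemma}\label{lem:initial}
Let $V=V'\oplus Ke$, and let $R_V^\circ$ be the sum of the terms of $R_V$ of least $e$-degree. Then $R_{V'}$, viewed as a function of the $V'$-components, divides $R_V^\circ$.
\end{lemma}

\begin{proof}
We may assume that $V'$ is big. With $r=[L_V:L_{V'}]$, it suffices to show that $C_{V'}^r$ divides the sum $C_V^\circ$ of the terms of least $e$-degree in $C_V$.
There are dense open subvarieties $U\subseteq X_V$ and $U'\subseteq X_{V'}$ such that $U$ is smooth, the elements of $V'$ have no common zero on $U$, and the projection $\pi\colon U\rightarrow U'$ is finite and flat of degree $r$.

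For $0\leq i\leq d$ let $f_i=f_i'+a_ie$ have independent indeterminates as coordinates, where $f_i'$ is the $V'$-component. Let $\Omega$ be an algebraic closure of the field generated over $K$ by the coordinates of $f_1,\dots,f_d$, and put $f_i^\varepsilon=f_i'+\varepsilon a_ie$.
By (C3), over an algebraic closure of $\Omega(\!(\varepsilon)\!)$ we have
$$
 C_V(f_0^\varepsilon,\dots,f_d^\varepsilon)\;=\;c\prod_P\big(f_0'(P)+\varepsilon a_0e(P)\big),
$$
where $P$ runs over the common zeros of $f_1^\varepsilon,\dots,f_d^\varepsilon$ on $X_V$.
The coefficient of the lowest power of $\varepsilon$ on the left is $C_V^\circ(f_0,\dots,f_d)$.
Scale each factor on the right to be a primitive linear form in the coordinates of $f_0$. By Gauss's lemma, $C_V^\circ(f_0,\dots,f_d)$ is then the product of their reductions, up to an element of $\Omega^\times$.
If $P$ specializes to a point of $U(\Omega)$ with image $Q$ under $\pi$, its factor reduces to a multiple of $f_0'(Q)$.

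Let $Q$ be a common zero of $f_1',\dots,f_d'$ on $X_{V'}$. By (C3) it lies in $U'$ and is a reduced point of the zero scheme.
Consider the subscheme $Z$ of $U\times{\rm Spec}\,\Omega[\![\varepsilon]\!]$ defined by $f_1^\varepsilon,\dots,f_d^\varepsilon$. The part of its special fibre above $Q$ is $\pi^{-1}(Q)$, which has length $r$.
At a point of $\pi^{-1}(Q)$, the elements $\varepsilon,f_1^\varepsilon,\dots,f_d^\varepsilon$ give a system of parameters of a regular local ring, hence a regular sequence.
So the completed local rings of $Z$ at these points are free over $\Omega[\![\varepsilon]\!]$, of total rank $r$.
The generic fibre of $Z$ is geometrically reduced by (C3), so $r$ distinct points $P$ specialize into $\pi^{-1}(Q)$.

Hence $\prod_Qf_0'(Q)^r$ divides $C_V^\circ$ as a polynomial in $f_0$ over $\Omega$, and by (C3) so does $C_{V'}^r$.
Since $C_{V'}$ is irreducible and involves $f_0$, Gauss's lemma gives divisibility in the polynomial ring over $K$ in all the variables.
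\end{proof}

\begin{lemma}\label{lem:balanced}
For every $\eta>0$ there is a big $V\subseteq L$ such that
$D(V)-D(V')\leq(d!+\eta)\dim(V/V')$ for all subspaces $V'\subseteq V$.
\end{lemma}

\begin{proof}
Put $\Phi(V)=D(V)-(d!+\eta)\dim V$. Let $W$ be spanned by $1$ and a finite set of generators of $L/K$, and let $\delta=\deg X_W$.
Then $D(W^j)=\delta j^d$ and $\dim W^j=\delta j^d/d!+O(j^{d-1})$, so
$$
 \Phi(W^j)\;=\;-\eta\,\delta j^d/d!+O(j^{d-1}).
$$
If $V\subseteq W^j$ is not big, then some $y\in W$ is transcendental over $L_V$. The sum $V+yV+\dots+y^jV\subseteq W^{2j}$ is then direct, so $\dim V\leq\dim W^{2j}/(j+1)$. Thus $\Phi(V)=O(j^{d-1})$, uniformly in such $V$.

Now fix a large $j$ and choose a subspace $V\subseteq W^j$ with $\Phi(V)$ minimal, which is possible because $D$ takes values in $\mathbb{N}$. By the two estimates $V$ is big, and $\Phi(V)\leq\Phi(V')$ is the desired inequality.
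\end{proof}

\begin{proposition}\label{prop:slope}
For $V$ as in Lemma \ref{lem:balanced}, with $\eta$ rational, $R_V$ has slope at most $(d+1)(d!+\eta)$.
\end{proposition}

\begin{proof}
Let $e_1,\dots,e_N$ be a basis of $V$ and let $V_j$ be the span of $e_1,\dots,e_j$.
For a nonzero polynomial $P$ let $\ini(P)$ be the sum of the terms for which $(m_N,\dots,m_1)$ is lexicographically least. This operation is multiplicative.
By Lemma \ref{lem:initial}, $\ini(R_{V_{j-1}})$ divides $\ini(R_{V_j})$, so each $\ini(R_{V_j})$ divides $\ini(R_V)$.
The multidegree of $\ini(R_V)$ therefore satisfies $m_1+\dots+m_j\geq(d+1)D(V_j)$, with equality for $j=N$. Hence
$$
 m_{j+1}+\dots+m_N\;\leq\;(d+1)\big(D(V)-D(V_j)\big)\;\leq\;(d+1)(d!+\eta)(N-j).\qedhere
$$
\end{proof}

We can now bound the local degree. In geometric terms, the lattice from Proposition \ref{prop:lattice} defines a model of $X_V$, and the number $\mu$ below is the multiplicity of its reduction modulo $\mathfrak{m}_u$ at the centre of $w$.

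\begin{proposition}\label{prop:degree}
Let $(K,v,t)\models\Ext_p$ with $p>(d+1)!$, and let $u$ be a coarsening of $v$ with $u(t)=0$.
Let $w$ be an extension of $u$ to $L$ with $Lw=Ku$.
Then $L/K$ has a transcendence basis $\underline{z}=(z_1,\dots,z_d)$ such that the henselizations with respect to $w$ satisfy
$$
 [L^h:K(\underline{z})^h]\;\leq\;(d+1)!.
$$
\end{proposition}

\begin{proof}
Put $k=Ku$. This field is infinite, since $v$ induces a nontrivial valuation on it.
Take $V$ as in Lemma \ref{lem:balanced} for $\eta=1/(d+2)$, and write $C=C_V$ and $r=[L:L_V]$.
By Proposition \ref{prop:slope}, $R_V=C^r$ has slope at most $E$ for some $E$ with $\lfloor E\rfloor=(d+1)!$.
Let $\Lambda$ be the lattice given by Proposition \ref{prop:lattice}, and scale $C$ so that $v_\Lambda(C)=0$.

We first choose a basis of $\Lambda$ adapted to $w$. Start with any basis and let $f$ be a member of least $w$-value.
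Sending $x$ to the residue of $x/f$ is an $\OO_v$-linear map $\Lambda\rightarrow Lw=k$.
As $k$ is the fraction field of the valuation ring $\OO_v/\mathfrak{m}_u$, the image is generated by the image of a single basis vector, which we call $e_N$.
Subtracting $\OO_v$-multiples of $e_N$ from the others gives a basis $e_1,\dots,e_N$ of $\Lambda$ with
\begin{equation}\label{eq:centre}
 w(e_j)>w(e_N)\qquad\text{for all }j<N.
\end{equation}

Write $C$ in this basis. Let $\bar{C}\neq0$ be its reduction modulo $\mathfrak{m}_u$, and let $\mu$ be the least $e_N$-degree of a monomial of $\bar{C}$.
Replacing $e_N$ by $te_N$ multiplies a term of $e_N$-degree $m$ by $t^m$. The terms of $C$ with $m<\mu$ have coefficients in $\mathfrak{m}_u$, whose $v$-values exceed every integer.
So $v_{\Lambda'}(C)\geq\mu$, and Proposition \ref{prop:lattice} gives
\begin{equation}\label{eq:rmu}
 r\mu\;\leq\;(d+1)!.
\end{equation}

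Let $H$ be the $K$-span of $e_1,\dots,e_{N-1}$, and let $H_0$ be their $\OO_u$-span. For $h_0,\dots,h_d\in H_0\otimes k$ expand
$$
 \bar{C}(h_0+Ye_N,h_1,\dots,h_d)\;=\;\sum_{j\geq\mu}Q_j(h_0,\dots,h_d)\,Y^j.
$$
By (C1), for $a_0,\dots,a_d\in k$ with $a_0\neq0$ we have
$$
 \bar{C}(h_0+Ya_0e_N,\dots,h_d+Ya_de_N)\;=\;\sum_{j\geq\mu}Q_j\Big(h_0,\,h_1-\frac{a_1}{a_0}h_0,\dots,h_d-\frac{a_d}{a_0}h_0\Big)(a_0Y)^j.
$$
By the definition of $\mu$, the coefficient of $Y^\mu$ on the left does not vanish identically. Hence $Q_\mu\neq0$.

Fix $h_1,\dots,h_d\in H_0$ whose reductions satisfy $Q_\mu(\,\cdot\,,\bar{h}_1,\dots,\bar{h}_d)\neq0$, and put $z_i=h_i/e_N$.
Call $h_0\in H_0$ {\em good} if $Q_\mu(\bar{h}_0,\dots,\bar{h}_d)\neq0$. Since $k$ is infinite, the good elements are Zariski dense in $H$.
Let $h_0$ be good and put $y=h_0/e_N$. By \eqref{eq:centre}, $y$ and the $z_i$ have positive value. The polynomial
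$$
 P(Y)\;=\;C(h_0-Ye_N,\;h_1-z_1e_N,\dots,h_d-z_de_N)\;\in\;\OO_u[\underline{z}][Y]
$$
is obtained by evaluating $C$ on elements of $V\otimes_KL[Y]$. We have $P(y)=0$ by (C2), since for $Y=y$ all $d+1$ arguments vanish at the point of $X_V(L)$ given by the inclusion $V\subseteq L$.
The reduction of $P$ is $\bar{C}(\bar{h}_0-Ye_N,\bar{h}_1,\dots,\bar{h}_d)$, which has a zero of order exactly $\mu$ at $0$.
So $P\neq0$, and $P$ has exactly $\mu$ roots of positive value, counted with multiplicity. Therefore $y$ is algebraic over $K(\underline{z})$, and of degree at most $\mu$ over $K(\underline{z})^h$.

These elements $y$ generate $L_V$ over $K$, so $\underline{z}$ is a transcendence basis of $L/K$.
As $\mu<p$, the finite extension $L_V^h/K(\underline{z})^h$ is separable, so it has only finitely many proper subextensions $M$.
For each of them, $\{h\in H:h/e_N\in M\}$ is a proper subspace of $H$, and some good $h_0$ avoids all these subspaces.
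Hence $[L_V^h:K(\underline{z})^h]\leq\mu$. Since $[L^h:L_V^h]\leq r$, the claim follows from \eqref{eq:rmu}.
\end{proof}

\section{Rational function fields}\label{sec:rational}

\noindent
The next proposition removes one transcendental element, and it needs no extremality.
Its proof rests on the familiar description of valuations on a rational function field by algebraic approximations of least degree, cf.~\cite{APZ88}.
Recall Ostrowski's lemma: the degree of a finite extension of henselian fields of characteristic $p$ is the product of the ramification index, the residue degree and a power of $p$.

\begin{proposition}\label{prop:onevariable}
Let $(L,w)$ be a valued field of characteristic $p$ and let $F\subseteq L$ be a nontrivially valued subfield with $Fw=Lw$.
Suppose that $z\in L$ is transcendental over $F$ and that $[L^h:F(z)^h]$ is finite and prime to $p$.
Then every existential $\Lring(F)$-sentence that holds in $L$ also holds in some algebraic extension $(F',w)$ of $(F,w)$ with $F'w=Fw$.
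\end{proposition}

\begin{proof}
Extend $w$ to an algebraic closure $\overline{L}$ of $L$. We may assume that $L$ is henselian and, after enlarging $F$, that $F$ is algebraically closed in $L$. Then $F$ is henselian, and by Ostrowski's lemma
$$
 e\;:=\;[L:F(z)^h]\;=\;(wL:wF(z)).
$$
Moreover,
\begin{equation}\label{eq:torsion}
 \text{the torsion subgroup of }wL/wF\text{ is a $p$-group.}
\end{equation}
Indeed, suppose that $mw(x)\in wF$ with $p\nmid m$. As $Fw=Lw$, there is $c\in F$ such that $x^m/c$ has residue $1$. By Hensel's lemma $c$ is an $m$-th power in $L$, hence in $F$, and so $w(x)\in wF$.

Let $a\in\overline{F}$ and $0\neq g\in F[Z]$. Factoring $g$ into linear factors shows:
\begin{equation}\label{eq:approx}
 \text{if }w(z-b)<w(z-a)\text{ for all roots $b$ of $g$, then }g(a)/g(z)\text{ has residue }1.
\end{equation}
Call $a$ {\em minimal} if $w(z-b)<w(z-a)$ for all $b\in\overline{F}$ of smaller degree over $F$.
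For each $b\in\overline{F}$, an element $a$ of least degree with $w(z-a)\geq w(z-b)$ is minimal.
If $a$ is minimal, then \eqref{eq:approx} applies to all $g$ of degree less than $[F(a):F]$, so
\begin{equation}\label{eq:minimal}
 F(a)w=Fw\qquad\text{and}\qquad wF(a)\subseteq wL.
\end{equation}

{\em Case 1: the set $\{w(z-b):b\in\overline{F}\}$ has no maximum.}
For each $g\neq0$, \eqref{eq:approx} applies to all minimal $a$ that are close enough to $z$.
Hence $wF(z)/wF$ is a torsion group, and so is $wL/wF$. By \eqref{eq:torsion} $e$ is a power of $p$, so $e=1$ and $L=F(z)^h$.
Let $\UU$ be an ultrafilter on the set of minimal elements that contains $\{a:w(z-a)>w(z-b)\}$ for every $b\in\overline{F}$.
By \eqref{eq:approx}, $z\mapsto(a)_a$ defines an embedding of valued fields $F(z)\rightarrow\prod_aF(a)/\UU$ over $F$.
The ultraproduct is henselian, so this embedding extends to $L$.
By \L o\'s's theorem the given sentence holds in some $F(a)$, and we conclude by \eqref{eq:minimal}.

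{\em Case 2: the maximum exists.}
It is attained at some minimal $a$. We have $w(z-a)\notin w\overline{F}$: otherwise, as $\overline{L}w=\overline{F}w$, there would be $c\in\overline{F}$ such that $(z-a)/c$ has residue $1$, and $a+c$ would be closer to $z$.
So with $F_1=F(a)$, the field $F_1(z)=F_1(z-a)$ has residue field $F_1w=Fw$.

By \eqref{eq:torsion}, \eqref{eq:minimal} and Ostrowski's lemma, $[F_1:F]$ is a power of $p$.
It equals $[F_1(z)^h:F(z)^h]$, because the minimal polynomial of $a$ stays irreducible over $L$.
So $(wF_1(z):wF(z))$ is a power of $p$, and therefore $(wL+wF_1(z):wF_1(z))=e$.
The extension $LF_1/F_1(z)^h$ has degree at most $e$, so it has degree exactly $e$ and trivial residue extension.
We may thus replace $(F,L,z)$ by $(F_1,LF_1,z-a)$, and then once more replace $F$ by its algebraic closure in $L$. With $e$ redefined accordingly, we now have \eqref{eq:torsion} and $w(z)\notin w\overline{F}$.

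Then $wF(z)=wF\oplus\ZZ w(z)$. The torsion subgroup of $wL/wF$ embeds into $wL/wF(z)$, which has order $e$, so it is trivial by \eqref{eq:torsion}.
Hence $wL/wF$ is infinite cyclic, and the class of $w(z)$ is $e$ times a generator.
By Hensel's lemma, $z=cy^e$ with $c\in F$ and $y\in L$. As $(wF(y):wF(z))=e$, we get $L=F(y)^h$.

Let $F'$ be an algebraic extension of $F$ with $F'w=Fw$ and $wF'=w\overline{F}$, obtained by successively adjoining roots of prime order that enlarge the value group.
Since $wF'$ is divisible and nontrivial, some elementary extension $F^*$ of $(F',w)$ contains an element $y^*$ whose value lies in the same cut of $wF'$ as $w(y)$.
The value of $\sum_ic_iy^i\in F[y]$ is $\min_i(w(c_i)+iw(y))$, and likewise for $y^*$. So $y\mapsto y^*$ is an embedding of valued fields $F(y)\rightarrow F^*$ over $F$, and it extends to $L$.
The given sentence therefore holds in $F^*$, hence in $F'$.
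\end{proof}

\section{Existential closedness}\label{sec:ec}

\noindent
From now on we fix $n\geq2$ and a prime $p>n!$. In this section $(K,v,t)\models\Ext_p$, and $u$ is a nontrivial coarsening of $v$ with $u(t)=0$.
We treat first extensions of $(K,u)$ with the same residue field, and then reduce Theorem \ref{thm:intro_AKE} to this case.

\begin{lemma}\label{lem:regular}
If $(L,w)$ is an extension of $(K,u)$ with $Lw=Ku$, then $L/K$ is regular.
\end{lemma}

\begin{proof}
Let $K'/K$ be finite. As $vK$ is a $\ZZ$-group, $uK$ is divisible, so $uK'=uK$.
With respect to the valuation induced by $v$, the extension $K'u/Ku$ therefore has ramification index $(vK':vK)$ and residue degree $[K'v:Kv]$.
Fact \ref{fact:extremal} gives $[K'u:Ku]\geq[K':K]$. Since $[K'L:L]\geq[K'u:Ku]$, the fields $K'$ and $L$ are linearly disjoint over $K$.
\end{proof}

We say that a field extension $L/K$ is {\em small} if either $\trdeg(L/K)<n$, or $L$ is a finite Galois extension of degree prime to $p$ of a rational function field $K(x_1,\dots,x_n)$.
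This property is preserved under linearly disjoint extension of the base field.

\begin{proposition}\label{prop:rational}
If $(L,w)$ is a small extension of $(K,u)$ with $Lw=Ku$, then $K\preccurlyeq_\exists L$ in $\Lring$.
\end{proposition}

\begin{proof}
Let $\varphi$ be an existential $\Lring(K)$-sentence that holds in $L$. We may assume that $L/K$ is finitely generated, and we argue by induction on $d=\trdeg(L/K)$.
By Lemma \ref{lem:regular}, $L/K$ is regular, so $L=K$ if $d=0$.

For $d\geq1$ there is a transcendence basis $\underline{z}$ such that $[L^h:K(\underline{z})^h]$ is prime to $p$.
If $d<n$, this follows from Proposition \ref{prop:degree}, as $(d+1)!\leq n!<p$.
If $d=n$ we take $\underline{z}=\underline{x}$, since the local degree in a Galois extension divides the degree.
Apply Proposition \ref{prop:onevariable} with $F=K(z_1,\dots,z_{d-1})$ and $z=z_d$. It shows that $\varphi$ holds in an extension of $(K,u)$ of transcendence degree $d-1$ with residue field $Ku$. By induction $\varphi$ holds in $K$.
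\end{proof}

\begin{lemma}\label{lem:rationalize}
Let $(L,w)$ be an extension of $(K,u)$ of finite transcendence degree with $Ku\preccurlyeq_\exists Lw$.
Then there are an elementary extension $(K',v',u')$ of $(K,v,u)$, a compositum $L'=K'L$ in which $K'$ and $L$ are linearly disjoint over $K$, and an extension $w'$ of $u'$ to $L'$ with $L'w'=K'u'$.
\end{lemma}

\begin{proof}
Put $k=Ku$ and $l=Lw$. We use induction on $\rho=\trdeg(l/k)$, which is finite by the Abhyankar inequality \cite[Theorem 3.4.3]{EP05}. The extension $l/k$ is regular, so $l=k$ if $\rho=0$.

Let $\rho>0$. Choose an ultrafilter $\UU$ for which there is a $k$-embedding $\iota\colon l\rightarrow k_1:=k^\UU$. Put $K_1=K^\UU$ and $L_1=K_1L\subseteq L^\UU$.
By \L o\'s's theorem, $K_1$ and $L$ are linearly disjoint over $K$, and $k_1$ and $l$ are linearly disjoint over $k$ inside $l^\UU$.

We claim that the residue field of $L_1$ is $l_1:=k_1l$.
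A nonzero element of $L_1$ is a quotient $f/f'$ of elements of $K_1V=V^\UU$, for some finite-dimensional $K$-subspace $V\subseteq L$.
The values of the nonzero elements of $V$ lie in finitely many cosets of $uK$. Let $g_1,\dots,g_s\in V$ represent the distinct cosets.
The residues of the elements of $g_j^{-1}V\cap\OO_w$ form a finite-dimensional $k$-space $W_j\subseteq l$.
By \L o\'s's theorem, each of $f$ and $f'$ has the form $cg_jx$, where $c\in K_1^\times$ and $x$ is a unit with residue in $k_1W_j$. If $f/f'$ is a unit, the index $j$ is the same for both, so the residue of $f/f'$ lies in $l_1$. This proves the claim.

Fix $\xi\in l\setminus k$. The field $l$ is the directed union of its smooth finitely generated $k$-subalgebras $A$ that contain $\xi$.
For each such $A$, $\iota$ defines a $k_1$-rational point of the smooth variety ${\rm Spec}(k_1\otimes_kA)$. So there is a valuation on $\Frac(k_1\otimes_kA)$ that is trivial on $k_1$, is centred at this point, and has residue field $k_1$.
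Form the ultraproduct of these valued fields with respect to an ultrafilter containing all the sets $\{A:A\supseteq A_0\}$, and restrict its valuation to $l_1$.
We obtain a valuation $\bar{w}$ on $l_1$, trivial on $k_1$, whose residue field embeds over $k_1$ into an ultrapower of $k_1$. Thus $k_1\preccurlyeq_\exists l_1\bar{w}$.
The nonzero element $\xi-\iota(\xi)$ has positive value, so $\trdeg(l_1\bar{w}/k_1)<\rho$.
The composition of the valuation of $L_1$ with $\bar{w}$ still extends $u^\UU$, and the induction hypothesis applies to it.
\end{proof}

\begin{fact}[{\cite[proof of Proposition 4.11]{ADF23}, \cite[Lemma 4.2]{AF26}}]\label{fact:complete}
Let $(k,v)$ be a complete valued field of characteristic $p$ with value group $\ZZ$, and let $(l,w)$ be an extension with the same value group. If $kv\preccurlyeq_\exists lw$, then $k\preccurlyeq_\exists l$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm:intro_AKE}]
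Since $p$ is odd, in every henselian field of characteristic $p$ with uniformizer $t$ we have
\begin{equation}\label{eq:def}
 x\in\OO\;\Longleftrightarrow\;\exists y\,(y^2=1+tx^2),\qquad
 x\notin\OO\;\Longleftrightarrow\;\exists x'\,(txx'=1\wedge x'\in\OO).
\end{equation}
Take an existential $\Lval(K)$-sentence that holds in $L$. By \eqref{eq:def} it is equivalent in $K$ to an existential $\Lring(K)$-sentence $\varphi$ which holds in a field $M\subseteq L^h$ obtained from $L$ by adjoining square roots of finitely many elements of $L$.
The extension $M/K$ is small, $t$ is a uniformizer of $M$, and $Kv\preccurlyeq_\exists Mw$.

These three properties persist if we replace $K$ by $K^\UU$ and $M$ by $K^\UU M\subseteq M^\UU$, for a nonprincipal ultrafilter $\UU$ on $\mathbb{N}$. So we may assume that $(K,v)$ is $\aleph_1$-saturated.
Let $u$ denote the coarsenings of $v$ and of $w$ that belong to the convex subgroup $\ZZ$.
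By saturation, $u$ is nontrivial on $K$, and $Ku$ is complete with respect to the induced valuation.
Fact \ref{fact:complete} gives $Ku\preccurlyeq_\exists Mu$.
By Lemma \ref{lem:rationalize} there is an elementary extension $K'$ of $K$ such that Proposition \ref{prop:rational} applies to $K'M/K'$.
Hence $\varphi$ holds in $K'$, and therefore in $K$.
\end{proof}

\section{Laurent series fields}\label{sec:Laurent}

\noindent
It remains to translate Theorem \ref{thm:intro_AKE} into statements about formulas. We keep the assumptions $n\geq2$ and $p>n!$.

\begin{proposition}\label{prop:down}
Let $(K,v,t)\subseteq(M,w,t)$ be models of $\Ext_p$ with $Kv\preccurlyeq_\exists Mw$. If $\varphi$ is a $\forall\exists_n$-formula and $\underline{a}$ is a tuple from $K$ with $M\models\varphi(\underline{a})$, then $K\models\varphi(\underline{a})$.
\end{proposition}

\begin{proof}
If $\varphi$ is a prenex existential formula with at most $n$ quantifiers, apply Theorem \ref{thm:intro_AKE} to the field generated over $K$ by a tuple of witnesses.
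The set of formulas with the stated property is closed under $\wedge$, $\vee$ and $\forall$.
\end{proof}

For a field $k$ of characteristic $p$, let $\Ext_p(k)$ consist of $\Ext_p$ together with axioms stating that the residue field is a model of $\Th(k)$.

\begin{corollary}\label{cor:universal}
Let $k$ be a finite or algebraically closed field of characteristic $p$.
There is a computable map $\sigma$ from $\forall\exists_n$-formulas to universal formulas of $\Lval(\varpi)$ such that $\Ext_p(k)\models\varphi\leftrightarrow\sigma\varphi$ for all $\varphi$.
\end{corollary}

\begin{proof}
Every embedding between models of $\Ext_p(k)$ induces an existentially closed embedding of residue fields.
By Proposition \ref{prop:down} and the \L o\'s--Tarski theorem \cite[Theorem 6.5.4]{Hod93}, each $\varphi$ is equivalent modulo $\Ext_p(k)$ to a universal formula in the same free variables.
As $\Ext_p(k)$ is computably axiomatizable, such a formula can be found by enumerating proofs.
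\end{proof}

\begin{corollary}\label{cor:complement}
Let $k$ be as in Corollary \ref{cor:universal} and let $K=\ls{k}$. If $f\colon X\rightarrow\mathbb{A}^m$ is a morphism of $K$-schemes of finite type with fibres of dimension less than $n$, then $K^m\setminus f(X(K))$ is defined by an existential $\Lring(K)$-formula.
\end{corollary}

\begin{proof}
We may assume that $X$ is affine. Let $\varphi(\underline{y})$ be the formula stating that $\underline{y}=f(\underline{x})$ for some point $\underline{x}$ of $X$.
Let $K_1\subseteq K_2$ be models of the elementary diagram of $(K,v_t,t)$, and let $\underline{b}\in K_1^m$.
If $\underline{x}\in X(K_2)$ and $f(\underline{x})=\underline{b}$, then $\trdeg(K_1(\underline{x})/K_1)<n$, so $K_1\models\varphi(\underline{b})$ by Theorem \ref{thm:intro_AKE}.
By the \L o\'s--Tarski theorem, $\neg\varphi$ is equivalent in $K$ to an existential $\Lval(K)$-formula, and \eqref{eq:def} eliminates the valuation.
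\end{proof}

To compare different residue fields we need the following known results.

\begin{fact}\label{fact:embed}
Let $(K,v)$ be an equicharacteristic henselian field with uniformizer $t$, and let $k$ and $l$ be fields.
\begin{enumerate}[$(a)$]
\item Some elementary extension of $(K,v)$ admits a section of its residue map \cite[Proposition 4.5]{ADF23}.
\item Assume {\rm(R4)}. The embedding $(Kv(t)^h,v_t,t)\rightarrow(K,v,t)$ induced by a section of the residue map is existentially closed \cite[Corollary 4.14]{ADF23}.
\item $(l(t)^h,v_t,t)\preccurlyeq_\exists(\ls{l},v_t,t)$, see \cite[Lemma 4.5]{AF16}.
\item If $\Th_{\forall\exists}(k)\subseteq\Th_{\forall\exists}(l)$ and $k$ is $\max\{|l|,\aleph_0\}$-saturated, then there is an existentially closed embedding $l\rightarrow k$ \cite[Lemma 3.1]{AF25}.
\end{enumerate}
\end{fact}

\begin{proposition}\label{prop:transfer}
Let $(K,v,t)$ and $(M,w,s)$ be models of $\Ext_p$ with $\Th_{\forall\exists}(Mw)\subseteq\Th_{\forall\exists}(Kv)$.
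Suppose that {\rm(R4)} holds, or that $(K,v,t)$ is $(\ls{l},v_t,t)$ or $(l(t)^h,v_t,t)$ for some field $l$.
Then $\Th_{\forall\exists_n}(M,w,s)\subseteq\Th_{\forall\exists_n}(K,v,t)$.
\end{proposition}

\begin{proof}
We use the same embeddings as in the proof of \cite[Proposition 6.4]{AF25}.
By Fact \ref{fact:embed}$(a)$--$(c)$, after replacing $K$ by an elementary extension if necessary, we have $K_0:=l(t)^h\preccurlyeq_\exists K$ with $l=Kv$.
Likewise we may assume that the residue map of $M$ has a section and that $Mw$ is sufficiently saturated.
Fact \ref{fact:embed}$(d)$ gives an existentially closed embedding $l\rightarrow Mw$, which lifts to an embedding $K_0\rightarrow M$ with $t\mapsto s$.

For a suitable ultrafilter $\UU$ there is an embedding $K\rightarrow K_0^\UU$ over $K_0$. Compose it with $K_0^\UU\rightarrow M^\UU$.
On residue fields the composite induces $l\rightarrow Mw\rightarrow(Mw)^\UU$, which is existentially closed.
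The claim now follows from Proposition \ref{prop:down}.
\end{proof}

\begin{corollary}\label{cor:reduction}
Assume {\rm(R4)}. There is a computable map
$\tau\colon\Sent_{\forall\exists_n}(\Lval(\varpi))\rightarrow\Sent_{\forall\exists}(\Lring)$
such that a model $(K,v,t)$ of $\Ext_p$ satisfies $\varphi$ if and only if $Kv$ satisfies $\tau\varphi$.
\end{corollary}

\begin{proof}
For an $\Lring$-sentence $\psi$ let $\psi^{\rm res}$ express that $\psi$ holds in the residue field.
Let $(M,w,s)\models\Ext_p\cup\{\varphi\}$. By Proposition \ref{prop:transfer} and compactness, there is $\psi_M\in\Th_{\forall\exists}(Mw)$ with $\Ext_p\models\psi_M^{\rm res}\rightarrow\varphi$.
By compactness again, there is a finite disjunction $\psi$ of sentences $\psi_M$ with $\Ext_p\models\varphi\leftrightarrow\psi^{\rm res}$.
Let $\tau\varphi$ be the first $\forall\exists$-sentence with this property found by enumerating proofs from $\Ext_p$.
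\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro_local}]
For $(a)$, apply Corollary \ref{cor:universal} to the negation of the given formula.
Corollary \ref{cor:complement} gives $(b)$.
In $(c)$, one reduction is the map $\sigma$ of Corollary \ref{cor:universal}, and the other is the inclusion of the universal sentences among the $\forall\exists_n$-sentences.
Both assertions of $(d)$ follow from Corollary \ref{cor:reduction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro_Laurent}]
All the valued fields involved are models of $\Ext_p$ by Fact \ref{fact:extremal}.
So $(a)$ and $(b)$ are instances of the unconditional case of Proposition \ref{prop:transfer}, and $(c)$ follows from Corollary \ref{cor:reduction}.
\end{proof}

Apart from the convenience of square roots in \eqref{eq:def}, the assumption $p>n!$ was used only to obtain a local degree prime to $p$ from Proposition \ref{prop:degree}.

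\begin{question}\label{q:all}
Does the conclusion of Theorem \ref{thm:intro_AKE} hold without any restriction on the size of $L/K$?
\end{question}

A positive answer would make $\Ext_p(\FF_q)$ model complete, by Robinson's test. Since $\FF_q(t)^h$ embeds into every model, this theory would then be complete, and $\ls{\FF_q}$ would be decidable.

\begin{thebibliography}{AFK22}

\bibitem[AFK22]{AFK22}
H.~Abban, M.~Fedorchuk and I.~Krylov.
Stability of fibrations over one-dimensional bases.
{\em Duke Math.~J.} 171, 2022. arXiv:1912.08779.

\bibitem[APZ88]{APZ88}
V.~Alexandru, N.~Popescu and A.~Zaharescu.
A theorem of characterization of residual transcendental extensions of a valuation.
{\em J.~Math.~Kyoto Univ.} 28:579--592, 1988.

\bibitem[ADF23]{ADF23}
S.~Anscombe, P.~Dittmann and A.~Fehm.
Axiomatizing the existential theory of $\ls{\FF_q}$.
{\em Algebra Number Theory} 17:2013--2032, 2023.

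\bibitem[AF16]{AF16}
S.~Anscombe and A.~Fehm.
The existential theory of equicharacteristic henselian valued fields.
{\em Algebra Number Theory} 10:665--683, 2016.

\bibitem[AF25]{AF25}
S.~Anscombe and A.~Fehm.
Universal-existential theories of fields.
{\em Proc.~Edinb.~Math.~Soc.}, doi:10.1017/S0013091525100771. arXiv:2405.12771.

\bibitem[AF26]{AF26}
S.~Anscombe and A.~Fehm.
Existential fragments of theories of henselian valued fields.
arXiv:2601.17395, 2026.

\bibitem[AK16]{AK16}
S.~Anscombe and F.-V.~Kuhlmann.
Notes on extremal and tame valued fields.
{\em J.~Symb.~Log.} 81:400--416, 2016.

\bibitem[AxK65]{AxK65}
J.~Ax and S.~Kochen.
Diophantine problems over local fields I.
{\em Amer.~J.~Math.} 87:605--630, 1965.

\bibitem[AKP12]{AKP12}
S.~Azgin, F.-V.~Kuhlmann and F.~Pop.
Characterization of extremal valued fields.
{\em Proc.~Amer.~Math.~Soc.} 140:1535--1547, 2012.

\bibitem[DS03]{DS03}
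J.~Denef and H.~Schoutens.
On the decidability of the existential theory of $\FF_p[\![t]\!]$.
In {\em Valuation theory and its applications II}, Fields Inst.~Commun.~33, pages 43--60, 2003.

\bibitem[Dit26]{Dit26}
P.~Dittmann.
Existential theories of henselian valued fields under a formal smoothness assumption.
arXiv:2602.20736, 2026.

\bibitem[EP05]{EP05}
A.~J.~Engler and A.~Prestel.
{\em Valued fields}. Springer, 2005.

\bibitem[Hod93]{Hod93}
W.~Hodges.
{\em Model theory}. Cambridge University Press, 1993.

\bibitem[KSZ92]{KSZ92}
M.~Kapranov, B.~Sturmfels and A.~Zelevinsky.
Chow polytopes and general resultants.
{\em Duke Math.~J.} 67:189--218, 1992.

\bibitem[KK26]{KK26}
H.~Knaf and F.-V.~Kuhlmann.
Large imperfect fields are existentially closed in function fields after finite constant extension.
arXiv:2606.01310, 2026.

\bibitem[Kol97]{Kol97}
J.~Koll\'ar.
Polynomials with integral coefficients, equivalent to a given polynomial.
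{\em Electron.~Res.~Announc.~Amer.~Math.~Soc.} 3:17--27, 1997.

\bibitem[Kuh01]{Kuh01}
F.-V.~Kuhlmann.
Elementary properties of power series fields over finite fields.
{\em J.~Symb.~Log.} 66:771--791, 2001.

\bibitem[Kuh16]{Kuh16}
F.-V.~Kuhlmann.
The algebra and model theory of tame valued fields.
{\em J.~Reine Angew.~Math.} 719:1--43, 2016.

\bibitem[Mum77]{Mum77}
D.~Mumford.
Stability of projective varieties.
{\em Enseign.~Math.} 23:39--110, 1977.

\bibitem[Sam55]{Sam55}
P.~Samuel.
{\em M\'ethodes d'alg\`ebre abstraite en g\'eom\'etrie alg\'ebrique}. Springer, 1955.

\end{thebibliography}

\end{document}
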